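\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{leftmargin=2.6em,itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\crk}{\operatorname{crk}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\IH}{\operatorname{IH}}
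\newcommand{\CH}{\operatorname{CH}}
\newcommand{\uCH}{\underline{\operatorname{CH}}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{\!q}}
\newcommand{\card}[1]{\lvert #1\rvert}

\title{Kazhdan--Lusztig polynomials of matroids\\ can have any positive shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the Kazhdan--Lusztig polynomials of matroids up to rescaling of
their nonconstant part. Given integers $a_1,\dots,a_d$ with $a_d\ne0$, the
polynomial $1+N(a_1t+\dots+a_dt^d)$ is a Kazhdan--Lusztig polynomial for some
integer $N\ge1$ if and only if every $a_i$ is positive. In that case it occurs
over each finite field for all large $N$. Sufficiency strengthens the
nonunimodality theorem of Cheng and Liu: the nonconstant coefficients can come
in any order. Necessity proves the conjecture of Elias, Proudfoot, and
Wakefield that there are no internal zeros. We also construct planar graphs for
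which neither the Kazhdan--Lusztig polynomial nor the $Z$-polynomial is
log-concave. This disproves the conjecture of Proudfoot, Xu, and Young that
$Z$-polynomials are real-rooted.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

All matroids in this paper are loopless. We write $L(M)$ for the lattice of
flats of $M$. For a flat $F$, we write $M|F$ for the restriction, $M/F$ for the
contraction, and $\crk F=\rk M-\rk F$ for the corank. By
\cite[Theorem~2.2]{BV}, the Kazhdan--Lusztig polynomials $P_M(t)$ of Elias,
Proudfoot, and Wakefield~\cite{EPW} are determined by three conditions:
\begin{enumerate}[label=\textup{(\roman*)}]
\item in rank zero, $P_M(t)=1$;
\item in positive rank, $\deg P_M(t)<\rk M/2$;
\item the $Z$-polynomial of Proudfoot, Xu, and Young~\cite{PXY},
\[
  Z_M(t)=\sum_{F\in L(M)}t^{\rk F}P_{M/F}(t),
\]
satisfies $Z_M(t)=t^{\rk M}Z_M(t^{-1})$.
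\end{enumerate}
Both polynomials depend only on $L(M)$. For $i\in\mathbb Z$, let $c_i(M)$ and
$z_i(M)$ be the coefficients of $t^i$ in $P_M(t)$ and $Z_M(t)$. Braden, Huh,
Matherne, Proudfoot, and Wang proved that these numbers are
nonnegative~\cite[Theorem~1.2]{SHT}.

It was conjectured in \cite[Conjecture~2.5]{EPW} that the sequence $(c_i(M))$
is log-concave and has no internal zeros. Real-rootedness was conjectured for
$P_M(t)$ in \cite[Conjecture~3.2]{GPY} and for $Z_M(t)$ in
\cite[Conjecture~5.1]{PXY}. Both polynomials are real-rooted for fans, wheels,
and whirls~\cite{LXY}, for thagomizer matroids and the graphs
$K_{2,n}$~\cite{ZhangThag}, and for sparse paving
matroids~\cite{XZ,ZhangSparse}. However, Cheng and Liu~\cite{CL} showed that
$P_M(t)$ can fail to be unimodal. By deleting points from projective geometries
over $\F_q$, they realized the polynomials
\begin{equation}\label{eq:CL-family}
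  \sum_{j=0}^k\qbinom kj t^j+st\qquad(k,s\ge0),
\end{equation}
where $\qbinom kj$ counts the $j$-dimensional subspaces of $\F_q^k$. Once $q$
and $k$ are fixed, only the linear coefficient of \eqref{eq:CL-family} can vary,
so there are at most two peaks. Their examples have no internal zeros and have
real-rooted $Z$-polynomials, so they leave those two conjectures open.
Badalov~\cite{Badalov} subsequently used projective deletions to prescribe the
indices $i\ge2$ at which the inverse Kazhdan--Lusztig polynomial fails to be
log-concave.

For symmetric groups, Polo~\cite{Polo} proved that every polynomial with
nonnegative integer coefficients and constant term $1$ is a Kazhdan--Lusztig
polynomial. Our main result solves the corresponding problem for matroids up to
scale.

\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $f(t)=a_1t+\dots+a_dt^d\in\mathbb Z[t]$ with $a_d\ne0$.
The following are equivalent.
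\begin{enumerate}[label=\textup{(\alph*)}]
\item There are a matroid $M$ and an integer $N\ge1$ with $P_M(t)=1+Nf(t)$.
\item The integers $a_1,\dots,a_d$ are all positive.
\item For every prime power $q$ and every sufficiently large integer $N$, there
is an $\F_q$-representable matroid $M$ with $P_M(t)=1+Nf(t)$.
\end{enumerate}
\end{theorem}

The implication from (b) to (c) comes from an explicit criterion, in which all
the nonconstant coefficients vary independently.

\begin{theorem}\label{thm:realization}
Let $q$ be a prime power, and let $c_1,\dots,c_d$ be positive integers with
\begin{equation}\label{eq:criterion}
  c_i\ge2\sum_{j=i+1}^d q^j\qbinom ji\,c_j^{\,i/j}
  \qquad(1\le i<d).
\end{equation}
Then $1+c_1t+\dots+c_dt^d$ is the Kazhdan--Lusztig polynomial of a simple
$\F_q$-representable matroid of any sufficiently large rank.
\end{theorem}

\begin{corollary}\label{cor:shapes}
Fix a prime power $q$.
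\begin{enumerate}[label=\textup{(\roman*)}]
\item For every permutation $w$ of $\{1,\dots,d\}$, some $\F_q$-representable
matroid $M$ has $\deg P_M(t)=d$ and
\[
  c_{w(1)}(M)<c_{w(2)}(M)<\dots<c_{w(d)}(M).
\]
In particular, the number of peaks is unbounded.
\item The zeros of the Kazhdan--Lusztig polynomials of $\F_q$-representable
matroids are dense in $\mathbb C$.
\end{enumerate}
\end{corollary}

For instance, the construction gives a binary matroid with the nonunimodal
Kazhdan--Lusztig polynomial
\begin{equation}\label{eq:cubic}
  1+449t+448t^2+512t^3.
\end{equation}
By Theorem~\ref{thm:main}, no example of smaller degree exists.

The implication from (a) to (b) rests on two inequalities that hold for all
matroids. If $M$ has odd rank $2j+1$, put $\tau(M)=c_j(M)$.

\begin{theorem}\label{thm:inequalities}
Let $M$ be a matroid and let $k\ge0$.
\begin{enumerate}[label=\textup{(\roman*)}]
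\item For every flat $F$, the polynomial $P_M(t)-P_{M|F}(t)P_{M/F}(t)$ has
nonnegative coefficients.
\item One has
\[
  c_{k+1}(M)\le\sum_{j\ge0}\ \sum_{\crk F=2j+1}\tau(M/F)\,c_{k-j}(M|F).
\]
\end{enumerate}
Consequently $c_{k+1}(M)\le\card{L(M)}\,c_k(M)$, and $P_M(t)$ has no internal
zeros.
\end{theorem}

Part (i) strengthens the nonequivariant case of the monotonicity theorem
$P_M\ge P_{M/F}$ of \cite[Theorem~1.4]{SHT}. Its analogue for $Z$-polynomials
is proved in \cite{Parity}. Its analogue for toric $g$-polynomials was
conjectured by Kalai and proved for rational polytopes by Braden and
MacPherson~\cite{BM}. Kalai used that inequality to show that $g_k=0$ implies
$g_{k+1}=0$ (see \cite{Braden}), and we follow his strategy, with part (ii) in
place of his identity for polytopes.

The matroids in Theorem~\ref{thm:realization} have the same $Z$-polynomials as
projective geometries. A different construction shows that log-concavity also
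fails for $Z_M(t)$, and that both failures occur among graphic matroids.

\begin{theorem}\label{thm:planar}
For every $k\ge2$ and $\varepsilon>0$, there is a simple planar graph whose
cycle matroid $M$ satisfies
\[
  z_k(M)^2<\varepsilon\,z_{k-1}(M)z_{k+1}(M)
  \qquad\text{and}\qquad
  c_k(M)^2<\varepsilon\,c_{k-1}(M)c_{k+1}(M).
\]
\end{theorem}

By Newton's inequalities, neither polynomial is real-rooted when
$\varepsilon\le1$. Hence \cite[Conjecture~5.1]{PXY} is false. Moreover, the
log-concavity conjecture for $P_M(t)$ fails for a single matroid that is
representable over every field.

Theorem~\ref{thm:realization} and Corollary~\ref{cor:shapes} are proved in
Section~\ref{sec:deletions}. In Section~\ref{sec:modules} we use intersection
cohomology modules to prove Theorem~\ref{thm:inequalities}, and we complete the
proof of Theorem~\ref{thm:main}. Section~\ref{sec:planar} contains the proof of
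Theorem~\ref{thm:planar}.

\section{Sums of projective deletions}\label{sec:deletions}

Fix a prime power $q$. Vector spaces in this section are finite-dimensional
over $\F_q$, and $\PP(W)$ is the set of one-dimensional subspaces of $W$. For
$D\subseteq\PP(W)$, put
\[
  f_D(t)=\sum_{\substack{0\ne A\le W\\ \PP(A)\subseteq D}}t^{\dim A}.
\]
Let $\mathcal S_q$ be the set of all polynomials $f_D$, as $W$ and $D$ vary. It
contains $f_\varnothing=0$.

\subsection{A monoid of Kazhdan--Lusztig polynomials}

We use the following formula of Cheng and Liu.

\begin{theorem}[{\cite[Theorem~1.1]{CL}}]\label{thm:CL}
Let $\dim V=r$ and $D\subseteq\PP(V)$, and suppose that $E=\PP(V)\setminus D$
spans $V$. Suppose also that
\[
  \dim A-\dim U<\frac{r-\dim U}{2}
\]
whenever $U<V$ is spanned by points of $E$ (possibly none), $U\le A\le V$, and
$\PP(A)\setminus\PP(U)\subseteq D$. Then the matroid $M$ represented by $E$ has
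$P_M(t)=1+f_D(t)$ and $Z_M(t)=\sum_j\qbinom rj t^j$.
\end{theorem}

Any deleted set satisfies these hypotheses once the ambient space is enlarged.

\begin{lemma}\label{lem:stable}
If $f\in\mathcal S_q$, then $1+f$ is the Kazhdan--Lusztig polynomial of a simple
$\F_q$-representable matroid of any sufficiently large rank.
\end{lemma}

\begin{proof}
Write $f=f_D$ with $D\subseteq\PP(W)$, and embed $W$ in a space $V$ of dimension
$r>2\dim W$. A vector space is spanned by the complement of any proper
subspace, so $\PP(V)\setminus D$ spans $V$. Let $U$ and $A$ be as in
Theorem~\ref{thm:CL}. The required inequality is clear if $A=U$. Otherwise $A$
is spanned by $A\setminus U\subseteq W$, and hence
\[
  \dim A-\dim U\le\dim W-\dim U<\frac{r-\dim U}2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:monoid}
The set $\mathcal S_q$ is closed under addition. For all $j\ge1$ and $m\ge0$, it
contains
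\[
  g_{j,m}(t)=\sum_{i=1}^j\qbinom ji q^{mi}t^i.
\]
\end{proposition}

\begin{proof}
Given $D_1\subseteq\PP(W_1)$ and $D_2\subseteq\PP(W_2)$, let $D$ be their union
in $\PP(W_1\oplus W_2)$. If $\PP(A)\subseteq D$, then $A\subseteq W_1\cup W_2$.
A vector space is never the union of two proper subspaces, so $A\le W_1$ or
$A\le W_2$. For $A\ne0$ exactly one of these holds. Thus
$f_D=f_{D_1}+f_{D_2}$.

Next let $\dim X=j$ and $\dim K=m$, and take
$D=\PP(X\oplus K)\setminus\PP(K)$. Then $\PP(A)\subseteq D$ if and only if
$A\cap K=0$, that is, if and only if $A$ is the graph of a linear map from a
subspace of $X$ to $K$. There are $\qbinom ji q^{mi}$ such graphs of dimension
$i$, so $f_D=g_{j,m}$.
\end{proof}

For $k\ge1$, the polynomial \eqref{eq:CL-family} is $1+g_{k,0}+s\,g_{1,0}$. The
polynomial \eqref{eq:cubic} is $1+g_{3,3}+393\,g_{1,0}$ with $q=2$.

\subsection{Prescribing the coefficients}

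For large $m$, the leading term of $g_{j,m}$ dominates the others. We can
therefore adjust one coefficient while changing the lower ones only slightly.
Alavi, Malde, Schwenk, and Erd\H{o}s~\cite{AMSE} used this idea for independence
polynomials of graphs, and Badalov~\cite{Badalov} superposes projective
deletions in a related way.

\begin{lemma}\label{lem:digits}
For all integers $j\ge1$ and $b\ge0$, there is $h_{j,b}\in\mathcal S_q$ of degree
at most $j$ such that
\[
  [t^j]h_{j,b}=b,
  \qquad
  0\le[t^i]h_{j,b}\le2q^j\qbinom ji\,b^{i/j}\quad(1\le i<j).
\]
\end{lemma}

\begin{proof}
Take $h_{j,0}=0$. For $b>0$, expand $b$ in base $q^j$:
\[
  b=\sum_{m=0}^\mu e_mq^{mj},\qquad 0\le e_m<q^j,\quad e_\mu\ne0.
\]
By Proposition~\ref{prop:monoid}, the polynomial $h_{j,b}=\sum_me_mg_{j,m}$ lies
in $\mathcal S_q$. Its coefficient of $t^i$ is $\qbinom ji\sum_me_mq^{mi}$, which
equals $b$ when $i=j$. Since $q^i\ge2$ and $q^{\mu j}\le b$,
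\[
  \sum_{m=0}^\mu e_mq^{mi}\le q^j\cdot2q^{\mu i}\le2q^jb^{i/j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Define integers $b_d,b_{d-1},\dots,b_1$ successively by
\[
  b_i=c_i-\sum_{j=i+1}^d[t^i]h_{j,b_j}.
\]
If $0\le b_j\le c_j$ for all $j>i$, then Lemma~\ref{lem:digits} and
\eqref{eq:criterion} give $0\le b_i\le c_i$. Hence every $h_{j,b_j}$ is defined.
By construction,
\[
  c_1t+\dots+c_dt^d=\sum_{j=1}^dh_{j,b_j}\in\mathcal S_q,
\]
and Lemma~\ref{lem:stable} applies.
\end{proof}

\begin{proof}[Proof that \textup{(b)} implies \textup{(c)} in
Theorem~\ref{thm:main}]
Put $c_i=Na_i$. The left side of \eqref{eq:criterion} is at least $N$, and the
right side is $O(N^{(d-1)/d})$. Thus Theorem~\ref{thm:realization} applies for
all large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shapes}]
For (i), apply the implication just proved with $a_{w(i)}=i$.

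For (ii), let $\zeta\in\mathbb C\setminus\mathbb R$. For large $d$, the points
$\zeta,\zeta^2,\dots,\zeta^d$ lie in no closed half-plane bounded by a line
through $0$. Then $0$ is an interior point of their convex hull, so
$\sum_{i=1}^d\alpha_i\zeta^i=0$ for some positive real numbers $\alpha_i$.
Approximate the $\alpha_i$ by rationals and clear denominators. This gives a
polynomial $f$ satisfying (b) with a zero as close to $\zeta$ as we wish. As
$N\to\infty$, the zeros of $1+Nf$ converge to those of $f$.
\end{proof}

\section{The intersection cohomology argument}\label{sec:modules}

The coefficients of $P_M(t)$ count the minimal generators of a module $\IH(M)$.
By duality, they also measure its socle. We prove
Theorem~\ref{thm:inequalities}(i) by constructing a surjection out of $\IH(M)$
and comparing generators. We prove part (ii) by using a nearly injective map
out of $\IH(M)$ and comparing socles.

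\subsection{The intersection cohomology module}

Modules are graded and finite-dimensional over $\Q$, and homomorphisms preserve
degrees. The module $B[-s]$ is $B$ with all degrees raised by $s$.

Let $M$ have ground set $E$ and rank $r$. The augmented Chow ring $\CH(M)$ is
the $\Q$-algebra with a generator $x_G$ of degree one for each flat $G\ne E$.
Writing $y_i=\sum_{G\not\ni i}x_G$ for $i\in E$, its relations are $x_Gx_{G'}=0$
for incomparable $G,G'$, and $y_ix_G=0$ for $i\notin G$. The $y_i$ generate the
graded M\"obius algebra $\HH(M)\subseteq\CH(M)$. This algebra has a basis
$(y_F)_{F\in L(M)}$, where $y_F$ is the product of the $y_i$ over any basis of
$F$. Let $\mm$ be its ideal of elements of positive degree, and put
$\uCH(M)=\CH(M)/\mm\CH(M)$. For a flat $G$, we regard $\HH(M|G)$-modules as
$\HH(M)$-modules on which $y_i$ acts by zero for $i\notin G$.

The \emph{stalk} of an $\HH(M)$-module $B$ at a flat $F$ is the graded vector
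space
\[
  B_F=B\big/\bigl(\mm B+\ann_B(y_F)\bigr)\cong(y_FB/\mm y_FB)[\rk F].
\]
We use the following results of Braden, Huh, Matherne, Proudfoot, and Wang.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H:IH}
The $\HH(M)$-module $\CH(M)$ has an indecomposable direct summand $\IH(M)$
containing $1$. There are perfect pairings
$\IH^j(M)\times\IH^{r-j}(M)\to\Q$ for which the $y_i$ are self-adjoint
\cite[Section~1.2 and Theorem~1.6]{SHT}.

\item\label{H:stalks}
The stalk $\IH(M)_F$ has Poincar\'e polynomial $P_{M/F}(t)$. For $B=\IH(M)$ and
every $p\ge0$, multiplication by the elements $y_F$ induces an isomorphism
\begin{equation}\label{eq:graded}
  \bigoplus_{\rk F=p}B_F[-p]\longrightarrow\mm^pB/\mm^{p+1}B
\end{equation}
\cite[Proposition~1.8, Theorem~1.9, and Sections~5--6]{SHT}.

\item\label{H:Rouquier}
There is a complex of $\HH(M)$-modules $0\to R^0\to R^1\to\cdots$, the small
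Rouquier complex, with the following properties. One has $R^0\cong\IH(M)$. Each
$R^i$ is a direct sum of modules $\IH(M|G)[-s]$, where $G$ is a flat and $s$ is
an integer with $\crk G=2s+i$. For every flat $F\ne E$, the complex of stalks
$R^\bullet_F$ is exact \cite[Section~8]{SHT}.
\end{enumerate}
The stalk of $\IH(M|G)$ at $F$ vanishes unless $F\subseteq G$. If
$F\subseteq G$, then \ref{H:stalks} for $M|G$ shows that its Poincar\'e
polynomial is $P_{(M|G)/F}(t)$. It also follows that \eqref{eq:graded} is an
isomorphism for each $B=R^i$.

For a nonempty flat $F\ne E$, we also need three homomorphisms of graded
algebras from \cite[Sections~2--3]{Semismall}. The first is
\[
  \theta:\CH(M|F)\longrightarrow\CH(M),
  \qquad x_G\longmapsto\sum_{G'\cap F=G}x_{G'}.
\]
It sends $y_i$ to $y_i$ for $i\in F$. The second is the surjection
\[
  \varphi_F:\CH(M)\longrightarrow\CH(M/F)
\]
that sends $x_G$ to $x_{G\setminus F}$ if $G\supseteq F$, and to zero otherwise.
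Its kernel is $\ann(y_F)$. The third is
\[
  \varphi^F:\CH(M)\longrightarrow\uCH(M/F)\otimes\CH(M|F),
\]
given by
\[
  \varphi^F(x_G)=
  \begin{cases}
    x_{G\setminus F}\otimes1&\text{if }G\supsetneq F,\\
    x_\varnothing\otimes1-\sum_{G'\subsetneq F}1\otimes x_{G'}&\text{if }G=F,\\
    1\otimes x_G&\text{if }G\subsetneq F,\\
    0&\text{otherwise.}
  \end{cases}
\]
It sends $y_i$ to $1\otimes y_i$ for $i\in F$, and to zero for $i\notin F$.

\subsection{Absence of internal zeros}

\begin{proposition}\label{prop:surjection}
For every nonempty flat $F\ne E$, there is a surjection of $\HH(M)$-modules
\[
  \IH(M)\longrightarrow\IH(M)_F\otimes\IH(M|F),
\]
where $\HH(M)$ acts on the second tensor factor.
\end{proposition}

\begin{proof}
Let $\rho:\CH(M)\to\uCH(M/F)$ be $\varphi_F$ followed by the quotient map. The
map $\varphi_F$ sends $y_i$ to $y_i$ for $i\notin F$ and to zero for $i\in F$, so
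\[
  \ker\rho=\mm\CH(M)+\ann(y_F).
\]
Since $\IH(M)$ is a direct summand of $\CH(M)$, the graded subspace
$S=\rho(\IH(M))$ is isomorphic to $\IH(M)_F$. Comparing $\rho$ and $\varphi^F$ on
the generators $x_G$ shows that, for all $u\in\CH(M)$,
\begin{equation}\label{eq:leading}
  \varphi^F(u)\in\rho(u)\otimes1+\uCH(M/F)\otimes\CH^{>0}(M|F).
\end{equation}

Write $I=\IH(M|F)$. Choose module projections $\pi:\CH(M)\to\IH(M)$ and
$\pi':\CH(M|F)\to I$, a graded linear projection $\lambda:\uCH(M/F)\to S$, and a
graded linear map $\sigma:S\to\IH(M)$ with $\rho\sigma=\mathrm{id}_S$. Define
\begin{align*}
  \Phi&:\IH(M)\longrightarrow S\otimes I,
    &\Phi(u)&=(\lambda\otimes\pi')\bigl(\varphi^F(u)\bigr),\\
  \Psi&:S\otimes I\longrightarrow\IH(M),
    &\Psi(v\otimes b)&=\pi\bigl(\sigma(v)\,\theta(b)\bigr).
\end{align*}
The map $\Phi$ is $\HH(M)$-linear, and $\Psi$ commutes with $y_i$ for $i\in F$.
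Hence $\Delta=\Phi\Psi-\mathrm{id}$ is an endomorphism of the $\HH(M|F)$-module
$S\otimes I$. Since $\Psi(v\otimes1)=\sigma(v)$, equation \eqref{eq:leading} gives
\begin{equation}\label{eq:Delta}
  \Delta(v\otimes1)\in S\otimes I^{>0}\qquad(v\in S).
\end{equation}

A homogeneous basis of $S$ decomposes $S\otimes I$ into indecomposable modules
$I[-s]$. Consider a matrix entry $I[-s]\to I[-s']$ of $\Delta$. If $s\ne s'$, the
two modules begin in different degrees. If $s=s'$, the entry preserves the
grading of $I$, so it kills $1$ by \eqref{eq:Delta}. In neither case is it an
isomorphism. For a finite direct sum of finite-dimensional indecomposable
modules, the Jacobson radical of the endomorphism ring consists of the matrices
with no invertible entry. Therefore $\Phi\Psi=\mathrm{id}+\Delta$ is invertible,
and $\Phi$ is surjective.
\end{proof}

The next statement collects what we need from the Rouquier complex. The
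multiplicities in all of its terms are computed in \cite[Section~8]{SHT}; we
include the short argument for $R^1$.

\begin{lemma}\label{lem:injection}
There is a homomorphism of $\HH(M)$-modules
\[
  \partial:\IH(M)\longrightarrow
  \bigoplus_{j\ge0}\ \bigoplus_{\crk F=2j+1}\IH(M|F)[-j]^{\oplus\tau(M/F)}
\]
that is injective in every degree less than $r$.
\end{lemma}

\begin{proof}
Take the differential $\partial:R^0\to R^1$ from \ref{H:Rouquier}. Fix a flat $F$
of corank $2j+1$, and let $m_F$ be the multiplicity of $\IH(M|F)[-j]$ in $R^1$.
Consider the stalk at $F$ of a summand $\IH(M|G)[-s]$ of $R^i$, where
$G\supseteq F$. If $G=F$, it is one-dimensional and lies in degree
$(\crk F-i)/2$. If $G\supsetneq F$, it lies in degrees strictly less than
\[
  s+\frac{\rk G-\rk F}2=\frac{\crk F-i}2.
\]
Thus the degree $j$ part of $R^\bullet_F$ has the form
\[
  0\longrightarrow\Q^{\tau(M/F)}\longrightarrow\Q^{m_F}\longrightarrow0
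  \longrightarrow\cdots.
\]
Exactness gives $m_F=\tau(M/F)$, which identifies $R^1$ with the stated module.

Exactness also shows that $\partial$ is injective on the stalk at each flat other
than $E$. By \eqref{eq:graded}, it induces injections
$\mm^pR^0/\mm^{p+1}R^0\to\mm^pR^1/\mm^{p+1}R^1$ for all $p<r$. Hence
$\ker\partial\subseteq\mm^r\IH(M)$, which vanishes in degrees less than $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequalities}]
Part (i) is trivial if $F=\varnothing$ or $F=E$. Otherwise, reducing the map of
Proposition~\ref{prop:surjection} modulo $\mm$ gives a surjection
\[
  \IH(M)_\varnothing\longrightarrow\IH(M)_F\otimes\IH(M|F)_\varnothing.
\]
By \ref{H:stalks}, the two sides have Poincar\'e polynomials $P_M(t)$ and
$P_{M/F}(t)P_{M|F}(t)$. This proves (i).

The socle of a module is the submodule annihilated by $\mm$. By \ref{H:IH}, the
socle of $\IH(M)$ is the orthogonal complement of $\mm\IH(M)$, so it has
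dimension $c_i(M)$ in degree $r-i$. The map $\partial$ of
Lemma~\ref{lem:injection} sends socles to socles and is injective in degree
$r-k-1$. In that degree, the socle of $\IH(M)$ has dimension $c_{k+1}(M)$. For
$\crk F=2j+1$, the socle of $\IH(M|F)[-j]$ in the same degree has dimension
\[
  c_{\rk F-(r-k-1-j)}(M|F)=c_{k-j}(M|F).
\]
This proves (ii).

Finally, each summand in (ii) equals $c_j(M/F)\,c_{k-j}(M|F)$. It is at most the
coefficient of $t^k$ in $P_{M/F}(t)P_{M|F}(t)$, and hence at most $c_k(M)$ by (i).
Summing over $F$ gives $c_{k+1}(M)\le\card{L(M)}\,c_k(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:deletions} shows that (b) implies (c), and (c) clearly implies
(a). Assume (a). Then $c_d(M)=Na_d$ is nonzero, hence positive.
Theorem~\ref{thm:inequalities} and descending induction give $Na_i=c_i(M)>0$ for
$1\le i\le d$.
\end{proof}

\begin{remark}
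Theorem~\ref{thm:main} does not describe the set of Kazhdan--Lusztig polynomials
without rescaling. Condition \eqref{eq:criterion} is sufficient but not
necessary. We do not know whether some bound of the form
$c_{i+1}(M)\le K_i\,c_i(M)^{(i+1)/i}$, with $K_i$ independent of $M$, holds for
all $i\ge1$.
\end{remark}

\section{Planar counterexamples to log-concavity}\label{sec:planar}

We subdivide every edge but one of a fixed graph and count flats of small corank
asymptotically. This device comes from the counterexamples to log-concavity of
flat counts by Larson~\cite{Larson} and by Divoux, Larson, Lowen, and
Wang~\cite{DLLW}, which use generalized theta graphs. For the $Z$-polynomial we
need a graph in which the exceptionally numerous flats also have contractions
with $\tau>0$.

\subsection{Flats of small corank}

Since $z_i(M)=z_{\rk M-i}(M)$, the definition of $Z_M(t)$ and the degree bound on
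$P_{M/F}(t)$ give
\begin{equation}\label{eq:z-corank}
  z_i(M)=\sum_{i\le\crk F\le2i-1}c_{\crk F-i}(M/F)\qquad(i\ge1).
\end{equation}
All terms are nonnegative, and a flat of corank $2i-1$ contributes $\tau(M/F)$.

Let $\mathrm{Fan}_m$ be the cycle matroid of the cone over a path with $m$
vertices. It has rank $m$. The formulas of \cite{LXY} for fans and of \cite{PWY}
for uniform matroids of corank one give, for $j\ge0$,
\begin{equation}\label{eq:tau}
  \tau(\mathrm{Fan}_{2j+1})=\frac1{j+1}\binom{2j}j\ge1,
  \qquad
  \tau(U_{2j+1,2j+2})=\frac1{j+1}\binom{2j+2}j\ge1.
\end{equation}

Fix $k\ge2$, and put $m=2k+1$ and $\nu=3m-2$. Implied constants below depend only
on $k$.

\begin{definition}
For $n\ge2k$, construct a graph $\Gamma_n$ as follows. Begin with vertices
$a,b,v_1,\dots,v_m$ and an edge $e=ab$. Add internally disjoint paths with $n$
edges each, called \emph{strands}:
\begin{enumerate}[label=\textup{(\roman*)}]
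\item for $1\le i\le m$, one strand from $v_i$ to $a$ and one from $v_i$ to $b$;
\item for $1\le i<m$, two strands from $v_i$ to $v_{i+1}$.
\end{enumerate}
Let $M_n$ be the cycle matroid of $\Gamma_n$, and let $E$ be its ground set.
\end{definition}

The graph $\Gamma_n$ is simple and connected. To draw it in the plane, put the
$v_i$ in order on a horizontal line, put $a$ above and $b$ below, and route $e$
to the left of $v_1$. There are $4m-2=\nu+m$ strands, and
$\card E-\rk M_n=\nu$. Hence every flat $F$ satisfies
\begin{equation}\label{eq:complement}
  \card{E\setminus F}=\nu+\crk F-(\card F-\rk F).
\end{equation}

\begin{lemma}\label{lem:omitted}
A flat $F$ of $M_n$ of corank $j<m$ omits at most $\nu+j-1$ edges other than $e$.
\end{lemma}

\begin{proof}
Otherwise \eqref{eq:complement} shows that $F$ is a forest, that $e\in F$, and
that $\card{E\setminus F}=\nu+j$. The definition of $\Gamma_n$ groups the strands
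into $2m-1$ pairs. Each pair forms a cycle, after adding $e$ in case (i). The
forest $F$ omits an edge of this cycle, and a flat cannot omit exactly one edge
of a cycle. Since $e\in F$, it follows that $F$ omits at least two edges from
each pair of strands. Thus $\nu+j\ge2(2m-1)=\nu+m$, a contradiction.
\end{proof}

The bound of Lemma~\ref{lem:omitted} fails in corank $m$. This produces an extra
factor of $n$ in $z_{k+1}$.

\begin{proposition}\label{prop:growth}
One has
\begin{align}
  z_i(M_n)&=O(n^{\nu+2i-2})\qquad(0\le i\le k),\label{eq:upper}\\
  z_{k-1}(M_n)&\ge n^{\nu-1}\binom n{2k-3},\label{eq:lower-left}\\
  z_{k+1}(M_n)&\ge n^{\nu+2k+1}.\label{eq:lower-right}
\end{align}
\end{proposition}

\begin{proof}
The bound \eqref{eq:upper} is clear for $i=0$. For $1\le i\le k$, each flat $F$
in \eqref{eq:z-corank} has corank at most $2i-1<m$. By Lemma~\ref{lem:omitted},
it omits at most $\nu+2i-2$ of the $(4m-2)n$ edges other than $e$. There are
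therefore $O(n^{\nu+2i-2})$ such flats. By \eqref{eq:complement}, each $M_n/F$
has at most $\nu+2i-1$ elements, so its Kazhdan--Lusztig coefficients are bounded
independently of $n$. This proves \eqref{eq:upper}.

For the lower bounds, recall that a set of edges is a flat exactly when every
omitted edge joins two different components of the resulting spanning subgraph.
The corank is then one less than the number of components.

Put $A=\{a\}\cup\{v_i:i\text{ odd}\}$ and $B=\{b\}\cup\{v_i:i\text{ even}\}$.
Exactly $m$ strands have both ends in $A$ or both ends in $B$, and they form two
trees containing $A$ and $B$. The other $\nu$ strands join $A$ to $B$, as does
$e$. Fix one of these $\nu$ strands. Remove $2k-3$ edges from it, remove one edge
from each of the other $\nu-1$, and remove $e$. The components are the one
containing $A$, the one containing $B$, and $2k-4$ pieces of the fixed strand.
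Each removed edge joins different components, so we obtain
$n^{\nu-1}\binom n{2k-3}$ distinct flats of corank $2k-3$. Up to parallel edges,
each contraction is a cycle of length $2k-2$, so it has the lattice of flats of
$U_{2k-3,2k-2}$. Now \eqref{eq:z-corank} and \eqref{eq:tau} give
\eqref{eq:lower-left}.

Finally, keep $e$ and remove one edge from every strand. There is one component
containing $a$ and $b$, and one further component for each $v_i$. Each removed
edge again joins different components. We obtain $n^{\nu+m}$ distinct flats of
corank $m=2(k+1)-1$, and each contraction simplifies to $\mathrm{Fan}_m$. Now
\eqref{eq:z-corank} and \eqref{eq:tau} give \eqref{eq:lower-right}.
\end{proof}

\subsection{Comparison of coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Write $z_i=z_i(M_n)$ and $c_i=c_i(M_n)$. By Proposition~\ref{prop:growth},
\begin{equation}\label{eq:ratio}
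  \frac{z_k^2}{z_{k-1}z_{k+1}}
  =O\!\left(\frac{n^{2(\nu+2k-2)}}{n^{\nu+2k-4}\,n^{\nu+2k+1}}\right)
  =O(n^{-1}).
\end{equation}

To pass to the Kazhdan--Lusztig polynomial, use the identity
\[
  z_i-c_i=\sum_{s=1}^i\ \sum_{\rk F=s}c_{i-s}(M_n/F).
\]
There are $O(n^s)$ flats of rank $s$. By Theorem~\ref{thm:inequalities}(i), or by
\cite[Theorem~1.4]{SHT}, one has $c_{i-s}(M_n/F)\le c_{i-s}\le z_{i-s}$. For
$1\le i\le k+1$, the bound \eqref{eq:upper} therefore gives
\[
  0\le z_i-c_i=O\Bigl(\sum_{s=1}^in^{s}\,n^{\nu+2(i-s)-2}\Bigr)=O(n^{\nu+2i-3}).
\]
Comparing with \eqref{eq:lower-left} and \eqref{eq:lower-right}, we find that
$c_{k-1}/z_{k-1}$ and $c_{k+1}/z_{k+1}$ tend to $1$. Since $c_k\le z_k$,
equation \eqref{eq:ratio} gives $c_k^2/(c_{k-1}c_{k+1})=O(n^{-1})$. Both ratios
are less than $\varepsilon$ for large $n$.
\end{proof}

\begin{remark}
The estimates can be made explicit. For $k=2$ there are $18$ strands and
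$\nu=13$, so $z_1z_3\ge n^{31}$. By Lemma~\ref{lem:omitted}, there are at most
$2\sum_{j\le15}\binom{18n}j\le2\binom{18n+15}{15}$ flats of corank at most $3$.
A graphic matroid of rank $3$ has $c_1\le2$, so each such flat contributes at
most $2$ to $z_2$. For $n\ge10^{15}$ this gives $z_2<3\cdot10^7n^{15}$, and hence
$z_2^2<z_1z_3$. We have not tried to minimize $n$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:planar} does not decide whether Kazhdan--Lusztig polynomials of
graphic matroids are unimodal. For $Z$-polynomials, unimodality holds for every
matroid~\cite[Theorem~1.2]{SHT}.
\end{remark}

\end{document}
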